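# The heat smoothing conjecture: a threshold at p = 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the heat smoothing conjecture of Mendel and Naor for every $1<p<2$. It fails for real-valued functions by a power of the tail index, both on the Hamming cube and in Gauss space. The same construction disproves the Bernstein–Markov conjectures of Eskenazis and Ivanisvili in this range. For every $p\ge2$ we prove heat smoothing in Gauss space with the optimal constant, and on the cube up to a squared logarithm. In that range, the Hardy–Stein identity of Bañuelos, Bogdan and Luks reduces the problem to an energy bound.

## 1. The problem and the results

We work on the cube $\{-1,1\}^n$ with uniform measure, or on $\mathbb R^n$ with the standard Gaussian measure. Let $L$ multiply each Walsh or Hermite polynomial of degree $j$ by $j$, and put $P_t=e^{-tL}$. For $k\ge1$, the *tail space* $\mathcal T_k$ consists of the functions orthogonal to all polynomials of degree less than $k$.

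Mendel and Naor [MN, Remark 5.5] asked whether, for $1<p<\infty$ and $f\in\mathcal T_k$,
$$\|P_tf\|_p\le Ce^{-ckt}\|f\|_p,\qquad \|Lf\|_p\ge ck\|f\|_p, \tag{H}$$
with constants independent of $n$ and $k$. They allowed values in any $K$-convex Banach space. The first inequality is the *heat smoothing conjecture*, and it implies the second. The real-valued version is Conjecture 1.1 of [HMO]. The Gaussian version is posed in [EI2].

For polynomials $g$ of degree at most $k$, Eskenazis and Ivanisvili proposed the companion inequalities
$$\|Lg\|_p\le Ck\|g\|_p,\qquad \|\nabla g\|_p\le C\sqrt k\,\|g\|_p. \tag{B}$$
The first is posed in both settings [EI1, EI2], and the second in Gauss space [EI2, Question 3].

### Previous results

- Heilman, Mossel and Oleszkiewicz [HMO] proved (H) for $k=1$ and for $\{-1,0,1\}$-valued functions.
- For general $f$, the best known bound was $\|Lf\|_p\ge c_pk^{\alpha_p}\|f\|_p$, where $\alpha_p=\frac2\pi\arcsin\frac{2\sqrt{p-1}}p$ ([EI1]; see also [MN, V]). This exponent is less than $1$ unless $p=2$. For $p\ge2$, an argument of Meyer also gives the exponent $1/2$ [MN, Lemma 5.4].
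- In Gauss space, the second inequality in (H) was known in dimension one and for analytic polynomials [EI3].
- On the cube, (H) fails at $p=1$ [MN, IVX]. The range $1<p<\infty$ is called a major open problem in [IVX].
- Kosov [K] proved the Gaussian gradient inequality in (B) for even $p$. Chen, Chewi, Lu and Zhang [CCLZ] proved it for all $p\ge2$ and disproved it at $p=1$. They leave $1<p<2$ open and expect it to hold there.

### New results

The polynomials in these statements are real-valued.

**Theorem 1.** *Let $1\le p<2$. There are $\varepsilon,C>0$, depending only on $p$, such that the following holds on the cube and in Gauss space. For every $k$ there are a dimension $n$ and nonzero multilinear polynomials $f,g$ with*

*(a) $f\in\mathcal T_k$ and $\|Lf\|_p\le Ck^{1-\varepsilon}\|f\|_p$;*

*(b) $\deg g\le k$ and $\|Lg\|_p\ge C^{-1}k^{1+\varepsilon}\|g\|_p$. In Gauss space, also $\|\nabla g\|_p\ge C^{-1}k^{(1+\varepsilon)/2}\|g\|_p$.*

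Thus all four inequalities in (H) and (B) are false for $p<2$.

The vector-valued conjecture on the cube fails for **every** $p$, even with the uniformly convex target $\ell_r$, $1<r<2$. To see this, take $f$ from (a) for the exponent $r$ and put $\mathbf f(x)=f(x\,\cdot)\in L^r(\{-1,1\}^n)$. Then $\|\mathbf f(x)\|_r=\|f\|_r$ and $\|L\mathbf f(x)\|_r=\|Lf\|_r$ for every $x$.

**Theorem 2.** *In Gauss space, for $2\le p<\infty$ and every polynomial $f\in\mathcal T_k$,*
$$\|P_tf\|_p\le e^{-2kt/p}\|f\|_p,\qquad \|Lf\|_p\ge\frac{2k}p\|f\|_p .$$
*The constant $2/p$ in the exponent cannot be replaced by a larger constant independent of $k$.*

**Theorem 3.** *There is an absolute constant $c>0$ such that on the cube, for $2\le p<\infty$ and $f\in\mathcal T_k$,*
$$\|P_tf\|_p\le\exp\Big(-\frac{ckt}{p\log^2(k+1)}\Big)\|f\|_p,\qquad \|Lf\|_p\ge\frac{ck}{p\log^2(k+1)}\|f\|_p .$$

So in both settings the optimal power of $k$ in (H) equals $1$ exactly when $p\ge2$. We do not determine the optimal $\varepsilon$ in Theorem 1, or whether the logarithm in Theorem 3 can be removed.

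## 2. The Hardy–Stein remainder

For complex $a,b$ put
$$F_p(a,b)=|b|^p-|a|^p-p|a|^{p-2}\operatorname{Re}\big(\bar a(b-a)\big),$$
with $F_p(0,b)=|b|^p$. For real $a$ write $a^{\langle s\rangle}=|a|^s\operatorname{sgn}a$.

The idea of Bañuelos, Bogdan and Luks [BBL] is to express the loss of $L^p$ norm along a semigroup through $F_p$. They then treat the result as a weighted quadratic energy, counting each jump in one direction only. In our settings their identity reads, for $p>1$,
$$\|f\|_p^p-\|P_Tf\|_p^p=p\int_0^T\mathcal E_p(P_tf)\,dt,\qquad \mathcal E_p(f)=\mathbb E\,f^{\langle p-1\rangle}Lf .$$
On the cube and in Gauss space, respectively,
$$\mathcal E_p(f)=\frac1{2p}\sum_i\mathbb E\,F_p\big(f(x),f(x^i)\big),\qquad \mathcal E_p(f)=(p-1)\,\mathbb E|f|^{p-2}|\nabla f|^2 ,$$
where $x^i$ is $x$ with the $i$-th sign flipped. For polynomials the identity follows by differentiating $\|P_tf\|_p^p$.

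Suppose that
$$\mathcal E_p(f)\ge\Lambda\|f\|_p^p\quad\text{for all polynomials } f\in\mathcal T_k. \tag{2.1}$$
Since $P_t$ preserves $\mathcal T_k$, the identity gives $\|P_tf\|_p\le e^{-\Lambda t}\|f\|_p$. By density, this extends to all real $f\in\mathcal T_k\cap L^p$. Hölder's inequality gives $\|Lf\|_p\ge\Lambda\|f\|_p$. We prove Theorems 2 and 3 in the form (2.1).

We use two elementary estimates, valid for $1\le p\le2$ and all $\zeta\in\mathbb C$:
$$F_p(1,1+\zeta)=\frac p2\Big(|\zeta|^2-(2-p)(\operatorname{Re}\zeta)^2\Big)+O(|\zeta|^3), \tag{2.2}$$
$$0\le F_p(a,a+\zeta)\le C\min\big(|a|^{p-2}|\zeta|^2,\ |\zeta|^p\big). \tag{2.3}$$
To check them, scale to $a=1$. Use Taylor's formula for $|\zeta|\le1/2$ and the triangle inequality otherwise.

The dependence of (2.2) on the direction of $\zeta$ produces the counterexamples. A one-directional counting of jumps, similar to that in [BBL], appears on the cube. In Gauss space we estimate the second derivative of an extremal norm of holomorphic functions.

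## 3. Proof of Theorem 1

We construct an approximate eigenfunction of $L$, with eigenvalue $\lambda$, that is close in $L^p$ to two other functions. One lies in a tail space of index much larger than $\lambda$. The other has degree much smaller than $\lambda$.

The construction uses recursive composition, as is common in query complexity. The control of errors is in the spirit of robust polynomials [S].

Fix $1\le p<2$ and put $a=(2-p)/4$. Let $m$ be a large integer depending only on $p$, and set
$$\theta=1/m,\qquad N=m^3 .$$
In §§3.1–3.2, the constants $C,c>0$ depend only on $p$, and not on $m$. All polynomials are multilinear. A multilinear monomial of degree $s$ is an eigenfunction of $L$ with eigenvalue $s$ in both settings, so one argument covers both.

### 3.1. An approximate eigenfunction

Call a real polynomial $X$ *admissible* if $\mathbb EX=0$, $\mathbb EX^2=1$ and $\mathbb EX^4\le5$. By Hölder's inequality, $5^{-1/2}\le\|X\|_p\le1$.

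Given an admissible $X$, take copies $X_1,\dots,X_N$ in disjoint sets of variables and define
$$X'=\frac1A\operatorname{Im}\prod_{j=1}^N(1+i\theta X_j),\qquad A^2=\frac{(1+\theta^2)^N-(1-\theta^2)^N}2 .$$
Then $\mathbb EX'=0$ and $\mathbb E(X')^2=1$. As $m\to\infty$ we have $A^2\sim e^m/2$, so
$$\mathbb E(X')^4\le A^{-4}(1+2\theta^2+5\theta^4)^N=4+o(1).$$
Thus $X'$ is admissible for large $m$. Define $X^{(0)}=x_1$ and $X^{(\ell+1)}=(X^{(\ell)})'$.

Let $Z(X)$ be the degree of a random monomial of $X$, chosen with probability equal to its squared coefficient. Then $Z(X')$ is distributed as a sum of $\xi$ independent copies of $Z(X)$. Here $\xi$ is an independent binomial variable with parameters $N$ and $\theta^2/(1+\theta^2)$, conditioned to be odd. Its mean is $\mu=m+o(1)$, and its variance is at most $3m$ for large $m$.

The Galton–Watson formulas show that $Z(X^{(\ell)})$ has mean $\lambda=\mu^\ell$ and variance at most
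$$\frac{3m\lambda^2}{\mu(\mu-1)}\le\frac{4\lambda^2}m .$$
Since $|e^{-st}-e^{-\lambda t}|\le t|s-\lambda|$ for $s\ge0$, it follows that
$$\|P_tX^{(\ell)}-e^{-\lambda t}X^{(\ell)}\|_2\le\frac2{\sqrt m}\qquad(0\le t\le1/\lambda). \tag{3.1}$$

### 3.2. Two approximation properties

Consider the following properties of an admissible $X$. The approximants are real polynomials in the variables of $X$.

- $(T_k)$: There is $Y\in\mathcal T_k$ with $\|X-Y\|_p\le\theta^2$.
- $(D_d)$: One can write $X=\sum_{j\ge1}Y_j$ with $\deg Y_j\le jd$ and $\sum_{j\ge2}2^j\|Y_j\|_p\le\theta^2$.

Put $M_+=\lfloor(1+a)m\rfloor$ and $M_-=\lceil(1-a)m\rceil$.

**Lemma 4.** *For sufficiently large $m$, if $X$ has $(T_k)$ then $X'$ has $(T_{M_+k})$, and if $X$ has $(D_d)$ then $X'$ has $(D_{M_-d})$.*

*Proof.* In the two cases put, respectively,
$$b(z)=zY+(X-Y),\qquad b(z)=\sum_{j\ge1}z^jY_j .$$
In both cases $b(1)=X$ and $\|b(z)-zX\|_p\le3\theta^2$ for $|z|\le2$. Apply (2.2) with $\zeta=i\theta zX$, and then the triangle inequality. This gives
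$$\|1+i\theta b(z)\|_p\le1+\frac{\theta^2}2\Big(|z|^2-(2-p)(\operatorname{Im}z)^2\Big)+C\theta^3 .$$

Let $b_j$ be the copy of $b$ in the variables of $X_j$, and set
$$U(z)=\frac1A\prod_{j=1}^N(1+i\theta b_j(z))=\sum_{s\ge0}z^sU_s .$$
Then $\operatorname{Im}U(1)=X'$. By independence, and because $N\theta^2=m$ and $N\theta^3=1$,
$$\|U(z)\|_p\le C\exp\Big(m\Big[\frac{r^2-1}2-ar^2+a\operatorname{Re}z^2\Big]\Big),\qquad r=|z|\le2. \tag{3.2}$$

*The case $(T_k)$.* Here $U_s\in\mathcal T_{sk}$, because each term of $U_s$ contains $s$ copies of $Y$ in disjoint variables. Fix $r<1$, depending only on $p$, such that
$$(1-r^2)\big(\tfrac12+ar^2\big)>(1+a)\log(1/r).$$
This is possible because the ratio of the two sides tends to $(1+2a)/(1+a)$ as $r\to1$. Put
$$V(z)=U(z)\exp\big(amr^4(1-z^{-2})\big)=\sum_{s\in\mathbb Z}z^sV_s .$$
Then $V(1)=U(1)$. Each $V_s$ is a combination of the $U_j$ with $j\ge s$, so $V_s\in\mathcal T_{sk}$ for $s\ge1$.

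On $|z|=r$ we have $\operatorname{Re}z^2=r^4\operatorname{Re}z^{-2}$. Thus (3.2) and Cauchy's estimate give
$$\|V_s\|_p\le Cr^{-s}e^{-m(1-r^2)(1/2+ar^2)}\le Ce^{-cm}r^{M_+-s}.$$
The polynomial $Y'=\operatorname{Im}\sum_{s\ge M_+}V_s$ lies in $\mathcal T_{M_+k}$. Summing over $s<M_+$ gives $\|X'-Y'\|_p\le Ce^{-cm}\le\theta^2$.

*The case $(D_d)$.* Here $\deg U_s\le sd$. Fix $r\in(1,2)$, depending only on $p$, with $(\frac12-a)(r^2-1)<(1-a)\log r$. Put
$$V(z)=U(z)e^{am(1-z^2)}=\sum_{s\ge0}z^sV_s .$$
Then $V(1)=U(1)$ and $\deg V_s\le sd$. By (3.2),
$$\|V_s\|_p\le Cr^{-s}e^{m(1/2-a)(r^2-1)}\le Ce^{-cm}r^{M_--s}.$$
Define
$$Y_1'=\operatorname{Im}\sum_{s\le M_-}V_s,\qquad Y_j'=\operatorname{Im}\sum_{(j-1)M_-<s\le jM_-}V_s\quad(j\ge2).$$
Then $X'=\sum_jY_j'$ and $\deg Y'_j\le jM_-d$. For large $m$ we have $r^{M_-}\ge4$, and hence $\sum_{j\ge2}2^j\|Y'_j\|_p\le Ce^{-cm}\le\theta^2$. ∎

### 3.3. Conclusion

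Fix $m$ large. Then $2\le M_-<\mu<M_+$, so there is $\varepsilon\in(0,1)$ with
$$M_-^{1+\varepsilon}\le\mu\le M_+^{1-\varepsilon}.$$
The polynomial $x_1$ has $(T_1)$ and $(D_1)$. By Lemma 4, $X=X^{(\ell)}$ lies within $m^{-2}$ in $L^p$ of some $Y\in\mathcal T_{M_+^\ell}$. It also lies within $m^{-2}$ of some $g$ of degree at most $M_-^\ell$.

For (a), put $f=\lambda\int_0^{1/\lambda}P_tY\,dt\in\mathcal T_{M_+^\ell}$. By (3.1) and the contractivity of $P_t$,
$$\|f\|_p\ge\frac{1-e^{-1}}{\sqrt5}-\frac2{\sqrt m}-\frac1{m^2}\ge\frac14,\qquad \|Lf\|_p=\lambda\|Y-P_{1/\lambda}Y\|_p\le3\lambda .$$
Take the least $\ell$ with $M_+^\ell\ge k$. Then $\lambda\le(M_+k)^{1-\varepsilon}$, which proves (a).

For (b), the same estimates give $\|g\|_p\le2$ and $\|g-P_{1/\lambda}g\|_p\ge1/4$. We always have $\|g-P_tg\|_p\le t\|Lg\|_p$.

In Gauss space we also have $\|g-P_tg\|_p\le\sqrt{2t}\,\|\nabla g\|_p$. This is the Maurey–Pisier argument: for independent Gaussian vectors $x,y$, integrate the derivative of $g(x\cos\phi+y\sin\phi)$ over $0\le\phi\le\arccos e^{-t}$, and use $\arccos e^{-t}\le\sqrt{2t}$.

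Take the largest $\ell$ with $M_-^\ell\le k$. Then $\lambda\ge(k/M_-)^{1+\varepsilon}$, which proves (b). ∎

## 4. Proof of Theorem 3

Let $p\ge2$, $f\in\mathcal T_k$ and $\|f\|_p=1$. For mean-zero functions, [HMO] gives $\mathcal E_p(f)\ge\frac{2p-2}{p^2-2p+2}\ge\frac2p$. We may therefore assume $k\ge20$.

Write $D_iu(x)=(u(x)-u(x^i))/2$ and $\mathcal E(u)=\sum_i\|D_iu\|_2^2$. Put
$$g=f^{\langle p/2\rangle},\qquad d=4\mathcal E(g)>0 .$$
The Stroock–Varopoulos inequality
$$(a^{\langle p-1\rangle}-b^{\langle p-1\rangle})(a-b)\ge\frac{4(p-1)}{p^2}\big(a^{\langle p/2\rangle}-b^{\langle p/2\rangle}\big)^2$$
is Cauchy–Schwarz applied to $\int_a^b|s|^{p/2-1}ds$. It gives $\mathcal E_p(f)\ge d/(2p)$. By (2.1), it suffices to show that $d\ge ck/\log^2k$.

### Step 1. A slowly varying weight

We use a variant of Rubio de Francia's iteration. Let $G$ be the part of $g$ of degree at most $d$. Then $\|g-G\|_2^2\le\mathcal E(g)/d=1/4$. Form the Hilbert-space-valued function
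$$\mathbf G=\big((2d)^{-j/2}D_{i_1}\cdots D_{i_j}G\big)_{j\ge0,\ 1\le i_1,\dots,i_j\le n},\qquad v=|\mathbf G| .$$
We have
$$v\ge|G|,\qquad \mathbb Ev^2=\sum_j(2d)^{-j}\,\mathbb E\,GL^jG\le2,\qquad \sum_i|D_i\mathbf G|^2\le2dv^2 .$$
The last inequality is pointwise, so $\sum_i(v(x^i)-v(x))^2\le8d\,v(x)^2$. A zero of $v$ would spread to the whole cube. Since $G\neq0$, we conclude that $v>0$.

Put $\beta=1-2/p\in[0,1)$ and $\omega=v^\beta$. Since $|s^\beta-1|\le|s-1|$ for $s>0$,
$$\sum_i\Big(\frac{\omega(x^i)}{\omega(x)}-1\Big)^2\le8d . \tag{4.1}$$
Hölder's inequality and the relation $|f|=|g|^{1-\beta}$ give
$$\|f\omega\|_2\le\|f\|_p\|v\|_2^\beta\le\sqrt2,\qquad \mathbb E\,fg\omega\ge\mathbb E\,|g|\min(|g|,|G|)\ge\tfrac12 . \tag{4.2}$$

### Step 2. Counting each jump in one direction

Following Davies' perturbation method [D], consider $H=\omega^{-1}L\omega$ on complex $L^2$. As in [BBL], we orient the jumps. Direct each edge $x\to y$ so that $\rho=\omega(y)/\omega(x)\ge1$, and write $\delta u=u(y)-u(x)$. Then
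$$\langle Hu,w\rangle=2^{-n-1}\sum_{x\to y}\big(\delta u+(1-\rho^{-1})u(x)\big)\,\overline{\big(\delta w-(\rho-1)w(x)\big)} .$$
The orientation ensures $0\le1-\rho^{-1}\le\rho-1$. Moreover, by (4.1),
$$2^{-n-1}\sum_{x\to y}|\delta u|^2=\mathcal E(u),\qquad 2^{-n-1}\sum_{x\to y}(\rho-1)^2|u(x)|^2\le4d\|u\|_2^2 .$$
For $0<\eta\le1$, Cauchy–Schwarz yields
$$|\langle Hu,u\rangle-\mathcal E(u)|\le\eta\,\mathcal E(u)+8d\eta^{-1}\|u\|_2^2, \tag{4.3}$$
$$|\langle Hu,w\rangle|\le\big(\mathcal E(u)^{1/2}+2\sqrt d\,\|u\|_2\big)\big(\mathcal E(w)^{1/2}+2\sqrt d\,\|w\|_2\big). \tag{4.4}$$

If $\operatorname{Re}z\ge\eta|z|$, then (4.3) gives $\operatorname{Re}(z\langle Hu,u\rangle)\ge-8d\eta^{-2}(\operatorname{Re}z)\|u\|_2^2$. Hence $\|e^{-zH}\|_{2\to2}\le e^{8d\eta^{-2}\operatorname{Re}z}$. By (4.2), the entire function
$$\Phi(z)=\mathbb E\big[f\,e^{-zL}(\omega g)\big]=\mathbb E\big[f\omega\,e^{-zH}g\big]$$
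satisfies
$$|\Phi(z)|\le\sqrt2\,e^{8d\eta^{-2}\operatorname{Re}z}\qquad(\operatorname{Re}z\ge\eta|z|). \tag{4.5}$$

For real $t\ge0$, put $u=e^{-tH}g-g$. Using (4.3) with $\eta=1/2$, and (4.4), we get
$$\frac12\frac{d}{dt}\|u\|_2^2=-\langle Hu,u\rangle-\langle Hg,u\rangle\le Cd\,(1+\|u\|_2^2).$$
So there is an absolute $c_0>0$ such that $\|u\|_2\le1/8$ for $t\le c_0/d$. By (4.2),
$$\Phi(t)\ge1/4\qquad(0\le t\le c_0/d). \tag{4.6}$$

### Step 3. The maximum principle

We may assume $176d\le k$ and $40d\le c_0k$, since otherwise we are done.

Because $f\in\mathcal T_k$, the function $\Phi$ is a polynomial in $e^{-z}$ divisible by $e^{-kz}$. Periodicity and (4.5) with $\eta^{-2}=11$ give $|\Phi|\le\sqrt2e^{88d}$ on $\operatorname{Re}z=1$. The Schwarz lemma then gives $|\Phi|\le\sqrt2e^{-k/2}$ on $\operatorname{Re}z=2$.

Put $\alpha=1+1/\log k$ and $\eta=\cos\frac\pi{2\alpha}$, so that $\eta\ge1/(1+\log k)$. On the triangle $\{|\arg z|\le\frac\pi{2\alpha},\ \operatorname{Re}z\le2\}$, consider the subharmonic function
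$$\log\frac{|\Phi(z)|}{\sqrt2}-8d\eta^{-2}\operatorname{Re}z+\frac k2\operatorname{Re}\,(z/2)^\alpha .$$
It is nonpositive on the slanted sides by (4.5), since $\operatorname{Re}z^\alpha=0$ there. It is nonpositive on the vertical side, since there $\operatorname{Re}(z/2)^\alpha=\cos(\alpha\phi)/\cos^\alpha\phi\le1$, where $\phi=\arg z$.

It is therefore nonpositive at $z=40/k$. Using (4.6) and $(20/k)^\alpha\ge20/(ek)$, we obtain
$$\frac{320\,d}{k\eta^2}\ge\frac{10}e-\log(4\sqrt2)>1 .$$
Thus $d\ge ck/\log^2k$. ∎

## 5. Proof of Theorem 2

The case $p=2$ is immediate. Let $p>2$ and $q=p/(p-1)\in(1,2)$.

It suffices to prove $\mathcal E_p(f)\ge2k/p$ for real $f\in C_c^\infty(\mathbb R^n)\cap\mathcal T_k$ with $\|f\|_p=1$. Indeed, a polynomial in $\mathcal T_k$ can be cut off smoothly, and its finitely many vanishing moments restored by adding small multiples of fixed test functions. This approximates it in the Gaussian Sobolev space $W^{1,p}$.

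Let $X$ be a standard Gaussian vector in $\mathbb R^n$. Let $Z$ be an independent standard complex Gaussian vector, with $\mathbb E|Z_j|^2=1$. For $u>0$, let $\mu_u$ be the law of $X+\sqrt{e^u-1}\,Z$ on $\mathbb C^n$. Define
$$\ell(Q)=\mathbb E\,f(X)Q(X),\qquad M(u)=\inf\Big\{\int|Q|^q\,d\mu_u:\ Q\text{ entire},\ \ell(Q)=1\Big\}.$$
Some polynomial satisfies $\ell(Q)=1$, so $M$ is finite. Subharmonicity and Hölder's inequality give
$$\int|Q|^qd\mu_u\ge\mathbb E|Q(X)|^q\ge|\ell(Q)|^q,$$
so $M\ge1$. We will prove three statements:

1. $\log M$ is concave on $(0,\infty)$.
2. $\limsup_{u\to0}u^{-1}\log M(u)\le\frac{pq}4\,\mathcal E_p(f)$.
3. $\liminf_{u\to\infty}u^{-1}\log M(u)\ge qk/2$.

Since $\log M\ge0$, statement 1 makes $u^{-1}\log M(u)$ nonincreasing. Statements 2 and 3 then give $\mathcal E_p(f)\ge2k/p$.

Comparing the two end slopes follows Berndtsson and Lempert [BL]. The weight $|Q|^{q-2}$ below is used as in Berndtsson and Păun [BP]. Applied directly, their method leaves an error proportional to $n$. We remove it by keeping the gradient term in Hörmander's inequality, a complex analogue of a device in [CFM].

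### 5.1. A dimension-free $\bar\partial$ estimate

The density of $\mu_u$ at $x+iy$ is
$$e^{-\varphi}=\pi^{-n}(ab)^{n/2}e^{-a|x|^2-b|y|^2},\qquad a=\frac1{e^u+1},\quad b=\frac1{e^u-1}.$$
Dots denote derivatives in $u$. Put $\sigma=-\dot\varphi$ and $\kappa=(a+b)/2=1/(2\sinh u)$. Direct differentiation gives
$$\ddot a=\dot a^2/\kappa,\qquad \ddot b=\dot b^2/\kappa,\qquad \dot a-\dot b=\frac{d^2}{du^2}\log(ab)=4\kappa^2 .$$
Since $\bar\partial_j\sigma=-(\dot ax_j+i\dot by_j)$, it follows that
$$\partial_j\bar\partial_l\varphi=\kappa\delta_{jl},\qquad \bar\partial_j^2\sigma=-2\kappa^2,\qquad -\dot\sigma=\kappa^{-1}|\bar\partial\sigma|^2-2n\kappa^2 . \tag{5.1}$$

Let $B_r\subset\mathbb C^n$ be the centered ball of radius $r$.

**Lemma 5.** *Let $r>1$, and let $Q\not\equiv0$ be holomorphic on $B_r$ with $\int_{B_r}|Q|^qd\mu_u<\infty$. There is a holomorphic function $R$ on $B_r$ such that*
$$\int_{B_r}\big(|\sigma-R/Q|^2+\dot\sigma\big)|Q|^q\,d\mu_u\le(2n\kappa^2+\kappa)\int_{B_r\setminus B_{r-1}}|Q|^q\,d\mu_u .$$

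*Proof.* Choose $\chi\in C_c^\infty(B_r)$ with $0\le\chi\le1$, with $\chi=1$ on $B_{r-1}$, and with $|\bar\partial\chi|\le1$. Choose a ball $D$ with $\operatorname{supp}\chi\subset D\Subset B_r$. For $0<\epsilon<1$ put
$$\psi=(1-q/2)\log(|Q|^2+\epsilon),\qquad \phi=\varphi+\psi .$$
The function $\psi$ is plurisubharmonic because $q<2$. Norms and adjoints below are those of $L^2(D,e^{-\phi})$.

Hörmander's basic inequality [H, §2.1] applies to $(0,1)$-forms $\alpha\in C^1(\bar D)\cap\operatorname{Dom}\bar\partial^*$. Since the complex Hessian of $\phi$ is at least $\kappa I$, it gives
$$\kappa\|\alpha\|^2+\sum_{j,l}\|\bar\partial_l\alpha_j\|^2\le\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2 .$$
These forms are dense in $\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial^*$ for the graph norm [H, §2.1].

Put $v=\sigma Q$ and $W=-\kappa\chi Q$. Let $\delta_j=\partial_j-(\partial_j\phi)$, so that $-\delta_j$ is the formal adjoint of $\bar\partial_j$. Since $W$ has compact support,
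$$\langle\bar\partial v,\alpha\rangle=\sum_j\langle\bar\partial_jv+\delta_jW,\alpha_j\rangle+\sum_j\langle W,\bar\partial_j\alpha_j\rangle .$$
Therefore $|\langle\bar\partial v,\alpha\rangle|^2\le\Gamma\,(\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2)$, where
$$\Gamma=\kappa^{-1}\sum_j\|\bar\partial_jv+\delta_jW\|^2+n\|W\|^2 .$$
By density this holds on $\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial^*$. Projecting $\alpha$ onto $\ker\bar\partial$ gives $|\langle\bar\partial v,\alpha\rangle|^2\le\Gamma\|\bar\partial^*\alpha\|^2$ on all of $\operatorname{Dom}\bar\partial^*$. By Hahn–Banach, the equation $\bar\partial w=\bar\partial v$ has a solution with $\|w\|^2\le\Gamma$. Thus $R=v-w$ is holomorphic on $D$, and $\|\sigma Q-R\|^2\le\Gamma$.

To compute $\Gamma$, integrate by parts:
$$\langle\bar\partial_jv,\delta_jW\rangle=-\langle\bar\partial_j^2v,W\rangle,\qquad \|\delta_jW\|^2=\|\bar\partial_jW\|^2+\int_D(\partial_j\bar\partial_j\phi)|W|^2e^{-\phi}.$$
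Together with (5.1), this gives
$$\Gamma=\int_D\Big(-\dot\sigma+2n\kappa^2(1-\chi)^2+\kappa|\bar\partial\chi|^2+\kappa\chi^2\sum_j\partial_j\bar\partial_j\psi\Big)|Q|^2e^{-\psi}\,d\mu_u .$$

Now let $\epsilon\to0$ and $D\uparrow B_r$. We have $|Q|^2e^{-\psi}\uparrow|Q|^q$. The contribution of the last term tends to zero by dominated convergence, because
$$\sum_j(\partial_j\bar\partial_j\psi)\,|Q|^2e^{-\psi}\le\frac{\epsilon}{|Q|^2+\epsilon}\,|Q|^{q-2}|\partial Q|^2\quad\text{a.e.}$$
Here the Hardy–Stein density $|Q|^{q-2}|\partial Q|^2$ is locally integrable. To see this, integrate the inequality
$$\sum_j\partial_j\bar\partial_j(|Q|^2+\epsilon)^{q/2}\ge\frac{q^2}4(|Q|^2+\epsilon)^{q/2-1}|\partial Q|^2$$
against a nonnegative test function and apply Fatou's lemma.

The weights $e^{-\phi}$ are locally bounded below, uniformly in $\epsilon$. Hence the functions $R$ form a normal family. Passing to a convergent subsequence and applying Fatou's lemma completes the proof. ∎

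### 5.2. Proof of statement 1

For large $r$, define
$$M_r(u)=\min\Big\{\int_{B_r}|Q|^qd\mu_u:\ Q\text{ holomorphic on }B_r,\ \ell(Q)=1\Big\}.$$
Since $f$ has compact support, normal families show that the minimum is attained and positive, and that $M_r\uparrow M$ as $r\to\infty$. Each $M_r$ is continuous, because $\varphi$ is continuous in $u$, uniformly on $B_r$.

Fix $u$ and a minimizer $Q$. Take $R$ from Lemma 5, and put $S=R/Q\in L^2(B_r,|Q|^q\mu_u)$. For small $\tau\in\mathbb C$, set
$$Q_\tau=Q-\frac2q\tau R,\qquad J(\tau)=\int_{B_r}|Q_\tau|^q\,d\mu_{u+2\operatorname{Re}\tau}.$$
Uniformly on $B_r$,
$$\frac{d\mu_{u+s}}{d\mu_u}=1+s\sigma+\frac{s^2}2(\sigma^2+\dot\sigma)+O(|s|^3).$$
Expand $|1-\frac2q\tau S|^q$ by (2.2), using (2.3) for dominated convergence. The mean of $J$ over the circle $|\tau|=\epsilon$ is then
$$M_r(u)+\epsilon^2\int_{B_r}\big(|\sigma-S|^2+\dot\sigma\big)|Q|^qd\mu_u+o(\epsilon^2).$$
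The restriction of $Q$ to $B_{r-1}$ is a competitor for $M_{r-1}$. By Lemma 5, the last integral is therefore at most $(2n\kappa^2+\kappa)(M_r(u)-M_{r-1}(u))$.

We also have $M_r(u+2\operatorname{Re}\tau)\le J(\tau)/|\ell(Q_\tau)|^q$, and $\log|\ell(Q_\tau)|$ has mean zero on small circles. By Jensen's inequality, $h_r=\log M_r$ satisfies
$$\limsup_{\epsilon\to0}\frac1{\epsilon^2}\int_0^{2\pi}\big[h_r(u+2\epsilon\cos\vartheta)-h_r(u)\big]\frac{d\vartheta}{2\pi}\le(2n\kappa^2+\kappa)\Big(1-\frac{M_{r-1}(u)}{M_r(u)}\Big). \tag{5.2}$$

The left side is a generalized second derivative. If it is at most $\eta$ on an interval, then $h_r-\eta u^2/2$ is concave there. Indeed, for $\eta'>\eta$, no affine perturbation of $h_r-\eta'u^2/2$ can have an interior minimum.

On each compact interval, the right side of (5.2) is bounded uniformly in $r$. So the functions $h_r$ become concave after subtracting a common quadratic. Their pointwise convergence to $\log M$ is consequently locally uniform. This in turn makes the right side of (5.2) tend to zero locally uniformly. Hence $\log M$ is concave. ∎

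### 5.3. Proof of statement 2

Put $g=f^{\langle p-1\rangle}$ and $s=\min(2,p-1)$. Then $s>1$ and $sq>2$. The gradient $\nabla g$ is Hölder continuous of order $s-1$, and it vanishes where $g=0$.

For $t=e^u-1$, define the entire function
$$Q_t(w)=(2\pi t)^{-n/2}\int_{\mathbb R^n}g(\xi)\exp\Big(-\frac1{2t}\sum_j(w_j-\xi_j)^2\Big)d\xi .$$
This kernel reproduces affine functions. Expanding $g$ about $x$ gives, uniformly in $x\in\mathbb R^n$ and $z\in\mathbb C^n$,
$$Q_t(x+\sqrt t\,z)=g(x)+\sqrt t\,\nabla g(x)\cdot z+O\big(t^{s/2}\,\Xi(z)\big),\qquad \Xi(z)=(1+|z|)^2e^{|\operatorname{Im}z|^2/2}.$$
Note that $\mathbb E\,\Xi(Z)^q<\infty$, since $q<2$.

Put $\mathcal F_t=F_q\big(g(X),Q_t(X+\sqrt tZ)\big)$. Use the first bound in (2.3) when the linear term exceeds the error, and the second bound otherwise. Since $|g|^{q-2}|\nabla g|^2=(p-1)^2|f|^{p-2}|\nabla f|^2$ on $\{g\ne0\}$, we get
$$t^{-1}\mathcal F_t\le C|f(X)|^{p-2}|\nabla f(X)|^2|Z|^2+Ct^{sq/2-1}\,\Xi(Z)^q .$$
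By (2.2) and dominated convergence,
$$\lim_{t\to0}t^{-1}\mathbb E\mathcal F_t=\frac{q^2}4\,\mathbb E\big[\mathbf 1_{g\ne0}\,|g|^{q-2}|\nabla g|^2\big]=\frac{pq}4\,\mathcal E_p(f).$$

The real number $\ell_t=\ell(Q_t)$ tends to $1$. Use the mean value property in $Z$, together with $g^{\langle q-1\rangle}=f$ and $\mathbb E|g|^q=1$. For small $t$, this gives
$$\int|Q_t|^qd\mu_u=1+q(\ell_t-1)+\mathbb E\mathcal F_t\le\ell_t^q+\mathbb E\mathcal F_t .$$
Thus $M(u)\le1+\ell_t^{-q}\,\mathbb E\mathcal F_t$, and statement 2 follows. ∎

### 5.4. Proof of statement 3

Here constants may depend on $f,n,k,q$. Let $u$ be large, put $r=e^{u/2}$, and let $Q$ attain $M(u)$.

On $B_{2r}$, the density of $\mu_u$ is at least $cr^{-2n}$. The submean inequality gives $|Q|\le CM(u)^{1/q}$ on $B_r$. By Cauchy's estimates, on the support of $f$ the function $Q$ differs from its Taylor polynomial of degree $k-1$ by at most $Cr^{-k}M(u)^{1/q}$.

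The functional $\ell$ annihilates that polynomial. Therefore
$$1=\ell(Q)\le Ce^{-ku/2}M(u)^{1/q}.$$
This proves statement 3, and with it the inequalities of Theorem 2. ∎

### 5.5. Optimality of $2/p$

Let $n=1$ and $e_\zeta(x)=e^{\zeta x-\zeta^2/2}=\sum_j\zeta^jH_j(x)/j!$, where $H_j$ are the Hermite polynomials. Then
$$P_te_\zeta=e_{e^{-t}\zeta},\qquad \log\|e_\zeta\|_p=\tfrac12\big((p-1)(\operatorname{Re}\zeta)^2+(\operatorname{Im}\zeta)^2\big).$$
For $b>0$ put $\zeta(z)=\frac b2\big(pz-(p-2)/z\big)$ and
$$V(z)=\frac{e_{\zeta(z)}}{\|e_b\|_p}\exp\Big(\frac{b^2(p-1)(p-2)}4\,(z^{-2}-1)\Big).$$
The $s$-th Laurent coefficient of $V$ lies in $\mathcal T_s$ for $s\ge1$. On the unit circle, $\log\|V\|_p$ vanishes and has constant radial derivative $b^2p(p-1)/2$. Hence, for $|z|=r$ near $1$,
$$\log\|V(z)\|_p=b^2\Big(\frac{p(p-1)}2\log r+O\big((1-r)^2\big)\Big).$$

Fix $0<\delta<1$ and let $k=\lfloor(1-\delta)b^2p(p-1)/2\rfloor$. Apply Cauchy's estimate on a fixed circle of radius $r<1$ close to $1$, as in Lemma 4. It shows that the $L^p$ distance from $V(1)=e_b/\|e_b\|_p$ to $\mathcal T_k$ tends to zero as $b\to\infty$. On the other hand,
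$$\|P_{1/k}V(1)\|_p\longrightarrow\exp\Big(-\frac2{(1-\delta)p}\Big).$$
Letting $\delta\to0$ proves optimality. ∎

## References

[BBL] R. Bañuelos, K. Bogdan, T. Luks, *Hardy–Stein identities and square functions for semigroups*, J. London Math. Soc. 94 (2016).

[BL] B. Berndtsson, L. Lempert, *A proof of the Ohsawa–Takegoshi theorem with sharp estimates*, J. Math. Soc. Japan 68 (2016).

[BP] B. Berndtsson, M. Păun, *Bergman kernels and the pseudoeffectivity of relative canonical bundles*, Duke Math. J. 145 (2008).

[CCLZ] F. Chen, S. Chewi, J. Lu, M. S. Zhang, *Sharp Gaussian divergence and Bernstein–Markov inequalities*, arXiv:2609.32851.

[CFM] D. Cordero-Erausquin, M. Fradelizi, B. Maurey, *The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems*, J. Funct. Anal. 214 (2004).

[D] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.

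[EI1] A. Eskenazis, P. Ivanisvili, *Polynomial inequalities on the Hamming cube*, Probab. Theory Related Fields 178 (2020).

[EI2] A. Eskenazis, P. Ivanisvili, *Dimension independent Bernstein–Markov inequalities in Gauss space*, J. Approx. Theory 253 (2020).

[EI3] A. Eskenazis, P. Ivanisvili, *Sharp growth of the Ornstein–Uhlenbeck operator on Gaussian tail spaces*, arXiv:2011.01359.

[H] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965).

[HMO] S. Heilman, E. Mossel, K. Oleszkiewicz, *Strong contraction and influences in tail spaces*, Trans. Amer. Math. Soc. 369 (2017).

[IVX] P. Ivanisvili, R. Vershynin, X. Xie, *Jackson's inequality on the hypercube*, arXiv:2410.19949.

[K] E. Kosov, *Dimension-free Markov–Bernstein inequalities for product measures*, arXiv:2606.13575.

[MN] M. Mendel, A. Naor, *Nonlinear spectral calculus and super-expanders*, Publ. Math. IHÉS 119 (2014).

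[S] A. A. Sherstov, *Making polynomials robust to noise*, Theory of Computing 9 (2013).

[V] A. Volberg, *Tail spaces estimates on Hamming cube and Bernstein–Markov inequality*, arXiv:2208.00472.
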